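\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\phase}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{The spectral threshold for bounded degree trees in expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how small $\la/d$ must be for an $(n,d,\la)$-graph to contain all large trees of maximum degree $\De$, when $d$ is at least polylogarithmic in $n$. For almost spanning trees we determine the exact threshold, which is
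\[
\frac{2\sqrt{\De-1}}{\De}.
\]
Below it, the graph contains every such tree on $(1-o(1))n$ vertices. Above it, even a tree on $d^{O(1)}$ vertices can be missing. For spanning trees we show that $\la/d\le(1-\eps)/(\De-1)$ suffices whenever $d\ge(\De\log n)^{K}$, where $K=K(\eps)$, and that the exponent of $\De$ in the ratio is best possible. Both results follow from one theorem comparing the spectral gap with the growth rate of the tree. It also shows that an arbitrarily small constant gap forces all spanning trees of sufficiently slow growth.
\end{abstract}
\maketitle

\section{Introduction}

Write $\T(n,\De)$ for the family of trees with $n$ vertices and maximum degree at most $\De$. A graph containing all of them is \emph{$\T(n,\De)$-universal}. Friedman and Pippenger~\cite{FP} showed that vertex expansion forces all bounded degree trees of small linear size, and Haxell~\cite{Hax} extended their method to larger trees. Spanning trees are much harder. Their universality threshold in random graphs was found by Montgomery~\cite{Mon19}; see~\cite{CLZ} for a recent refinement. This paper concerns deterministic host graphs.

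\subsection{Tree-universality in pseudorandom graphs}
An \emph{$(n,d,\la)$-graph} is a $d$-regular graph on $n$ vertices in which all adjacency eigenvalues but the largest have absolute value at most $\la$. Alon, Krivelevich and Sudakov~\cite{AKS} proved that a small constant ratio $\la/d$ forces all almost spanning bounded degree trees. The following form is due to Balogh, Csaba, Pei and Samotij.

\begin{theorem}[\cite{AKS,BCPS}]\label{old}
Let $0<\eps<1/2$. Every $(n,d,\la)$-graph with $\la/d\le\eps/\sqrt{8\De}$ is $\T((1-\eps)n,\De)$-universal.
\end{theorem}

\begin{question}[\cite{AKS}]\label{q}
Which condition on $\la/d$ forces $\T(n,\De)$-universality? In particular, does $\la/d\le c(\De)$ suffice?
\end{question}

After work of Johannsen, Krivelevich and Samotij~\cite{JKS}, Han and Yang~\cite{HY} showed that $d/\la\ge2\De^{5\sqrt{\log n}}$ suffices. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} lowered this to $C(\De)\log^3n$, which is recorded in~\cite{Wang} as the best known bound. A constant ratio is known to suffice for trees with linearly many leaves~\cite{PS} and for Hamilton cycles~\cite{DMMPS}. Brada\v c and Janzer~\cite{BJ} proved that any fixed ratio $\la/d<1$ forces a Hamilton cycle once $d$ is polylogarithmic in $n$.

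We ask for the true threshold. For almost spanning trees it is the spectral radius of the simple random walk on the infinite $\De$-regular tree.

\begin{theorem}\label{th1}
Let $\De\ge2$ and $\rho<2\sqrt{\De-1}/\De$. There are $K,c>0$ such that, for large $n$, every $(n,d,\la)$-graph with $\la\le\rho d$ and $d\ge\log^Kn$ contains every tree with maximum degree at most $\De$ and at most $(1-d^{-c})n$ vertices.
\end{theorem}

\begin{theorem}\label{low1}
Let $\De\ge3$ and $\rho>2\sqrt{\De-1}/\De$. For all large $t$ and all large even $m$ there is an $(n,d,\rho d)$-graph with $n=m(t+1)$ and $d=\De t$ that fails to contain some tree with maximum degree at most $\De$ and $d^{O(1)}$ vertices. The implied constant depends only on $\De$ and $\rho$.
\end{theorem}

In contrast to Theorem~\ref{old}, the threshold does not depend on the proportion of uncovered vertices. For spanning trees we prove the following.

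\begin{theorem}\label{th2}
For every $0<\eps\le1/2$ there is $K$ such that, for large $n$ and all $\De\ge2$, every $(n,d,\la)$-graph with
\[
\la\le\frac{(1-\eps)d}{\De-1}\qquad\text{and}\qquad d\ge(\De\log n)^K
\]
is $\T(n,\De)$-universal.
\end{theorem}

The hypothesis of Han and Yang forces $d\ge(\De\log n)^K$, so Theorem~\ref{th2} contains their spectral theorem. One might expect from Theorem~\ref{th1} that $d/\la\ge C\sqrt\De$ is enough for spanning trees as well. It is not: in a statement valid for all $\De$, the exponent of $\De$ in Theorem~\ref{th2} cannot be lowered.

\begin{theorem}\label{low2}
For all $\eps,K>0$ there are arbitrarily large $n$ and $\De$ and an $(n,d,\la)$-graph with $d\ge(\De\log n)^K$ and $d/\la\ge\De^{1-\eps}$ that is not $\T(n,\De)$-universal.
\end{theorem}

Two matters are not settled here. Our proofs need $d$ to be at least polylogarithmic, so they do not answer Question~\ref{q} for smaller degrees. Also, for fixed $\De\ge3$ we locate the threshold for spanning trees only between $1/(\De-1)$ and $2\sqrt{\De-1}/\De$.

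\subsection{Universality for trees of given growth}
The relevant parameter of a tree is its growth rate. For real $1\le b\le\De$, let $\T(n,\De,b)$ consist of the trees in $\T(n,\De)$ that have at most $\De b^t$ vertices at distance $t$ from any given vertex, for every $t$. Thus $\T(n,\De)=\T(n,\De,\De-1)$. For $0<\rho<1$ define $\beta(\rho)>1$ by
\[
\rho=\frac{2\sqrt{\beta(\rho)}}{\beta(\rho)+1}.
\]
This is a decreasing function of $\rho$, and $\rho^{-2}\le\beta(\rho)\le4\rho^{-2}$.

\begin{theorem}\label{main}
For every $\eps>0$ there are $K,c>0$ such that the following holds for large $n$. Let $\De\ge2$, $1\le b\le\De$ and $1/(2\De)\le\rho<1$ satisfy $\beta(\rho)\ge\De^\eps b$. Let $G$ be an $(n,d,\la)$-graph with $\la\le\rho d$ and $d\ge(\De\log n)^K$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ contains every member of $\T(n',\De,b)$ for every $n'\le(1-d^{-c})n$.
\item If also $b\rho\le1-\eps$, then $G$ contains every member of $\T(n,\De,b)$.
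\end{enumerate}
\end{theorem}

Take $b=\De-1$. Then $\rho<2\sqrt{\De-1}/\De$ is equivalent to $\beta(\rho)>b$, so Theorem~\ref{th1} follows from (a). For $\rho=(1-\eps)/b$ we have $\beta(\rho)\ge(1+2\eps)b^2\ge\De^\eps b$, so Theorem~\ref{th2} follows from (b).

\subsection{Further implications}
Part (b) applies to expanders with an arbitrarily small constant gap.

\begin{corollary}
For all $\rho<1$ and $\De\ge2$ there are $k,K$ such that, for large $n$, every $(n,d,\rho d)$-graph with $d\ge\log^Kn$ contains every tree in $\T(n,\De)$ whose vertices of degree at least three are pairwise at distance at least $k$.
\end{corollary}

Indeed, these trees lie in $\T(n,\De^2,\De^{1/k})$, and we may choose $k$ with $\De^{1/k}\rho<1$. As another example, fix $\De\ge3$ and $\eps>0$, and let $m\ge(\De+\eps)k$. The Kneser graph $K(m,k)$ has $n=\binom mk$, $d=\binom{m-k}k=n^{\Omega(1)}$ and $\la/d=k/(m-k)$. By Theorem~\ref{th2} it is $\T(n,\De)$-universal when $n$ is large.

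\subsection{Technical contribution}
The Friedman--Pippenger method needs expansion at every step, and the spectral condition guarantees only a factor $\rho^{-2}$ in a single step. Over many steps, balls grow at the larger rate $\beta(\rho)$, by the Chebyshev polynomial argument familiar from diameter bounds~\cite{CFM}. Our main new tool, Lemma~\ref{steer}, turns this growth into a \emph{steered} random walk. Its steps remain spread out, yet it dilutes any given crowd of walkers at the rate $\beta(\rho)$. Recomputing the steering as the tree grows gives an embedding lemma that needs expansion only on average (Lemma~\ref{small}).

Several other ingredients are adapted from earlier work. Random walks were used to embed trees in~\cite{SV} and to connect pairs in weak expanders in~\cite{BJ}. Random induced subgraphs of spectral expanders were used in~\cite{FHMV}. Lemma~\ref{round} is a simple version of the dependent rounding of~\cite{CVZ}. The division into leaves and bare paths is from~\cite{Kri}, and the absorbing scheme of Section~\ref{bare} is Montgomery's~\cite{Mon14}.

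\subsection{Basic notation}
In Sections~\ref{prel}--\ref{span} we fix $\eps,\De,b,\rho$ and $G$ as in Theorem~\ref{main}, and write $V=V(G)$. Implied constants depend only on $\eps$, and logarithms are natural. Put
\[
\La=\De\log n,\qquad\tau=\La^{-3},\qquad H=2\lceil\log^2n\rceil,\qquad\bar\rho=\rho+\La^{-2},\qquad\bar\beta=\beta(\bar\rho).
\]
We have $1-\rho=\Omega(1)$ and $\bar\beta=(1-o(1))\beta(\rho)$. Hence
\begin{equation}\label{par}
\bar\beta\ge\De^{\eps/2}b,\qquad\bar\beta\le16\De^2,\qquad\bar\rho\le\De^{-\Omega(1)},
\end{equation}
and $b\bar\rho\le1$ in the setting of (b). For $\alpha,\alpha'\in(0,1/\La]$, the notation $\alpha\ll\alpha'$ means $\alpha\le(\alpha')^C$ for a sufficiently large constant $C$. Any fixed hierarchy $1/d\ll\dots\ll1/\La$ can be realised by taking $K$ large.

Let $P$ be the adjacency matrix of $G$ divided by $d$, and let $B=P-\one\one^{\mathsf T}/n$, so that $\|B\|\le\rho$. A multiset of vertices is \emph{$\theta$-sparse} if it has at most $\theta d$ elements, with multiplicity, in every neighbourhood $N(w)$. It then has at most $\theta n$ elements in total.

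A rooted forest is \emph{admissible} if it is a subgraph of a tree in $\T(n',\De,b)$ for some $n'\le n$. A root may have an \emph{anchor} $x\in V$, in which case an embedding must map it into $N(x)$. Roots without anchors are \emph{free}. A \emph{heavy path} always continues to a child with the most descendants, until it reaches a leaf.

\section{Outline of the proofs}

We first learn to embed forests that occupy a small part of the available space, so that their images are sparse (Section~\ref{secsmall}). The forest is grown in $O(\log n)$ rounds. In each round we steer for $L$ levels and then follow heavy paths with the ordinary random walk. During the $L$ levels, branching multiplies the local density of the frontier by about $b^L$, while steering divides it by about $\bar\beta^L$. This is where the threshold comes from.

To embed a large tree (Section~\ref{secalmost}), we cut it into a forest of small height by removing short paths with few vertices hanging from them. We embed the top of this forest as a small forest. Each remaining level is given its own random vertex set and is embedded by rounding a fractional matching. Whatever fails is finished in a reserve, and the removed paths are then restored.

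If $b\rho<1$, the random walk mixes faster than the tree grows, and the vertices left uncovered form a sparse set. In Section~\ref{span} we absorb this set using leaves or bare paths. Theorems~\ref{low1} and~\ref{low2} are proved in the appendices.

\section{Preliminaries}\label{prel}

We use the standard Chernoff bounds and the following adapted version. Let $X_1,X_2,\ldots\in[0,s]$ be adapted to a filtration, and let $\mu_i$ be the conditional mean of $X_i$ given the past. With probability at least $1-n^{-10}$,
\begin{equation}\label{mart}
\sum_{i\le m}X_i\le2\sum_{i\le m}\mu_i+10s\log n\qquad\text{for all }m.
\end{equation}
This holds because $\exp\big(\sum_{i\le m}(X_i-2\mu_i)/s\big)$ is a supermartingale. We also use the Schur test: a matrix with absolute row sums at most $r$ and absolute column sums at most $r'$ has norm at most $\sqrt{rr'}$.

\subsection{Random partition of expanders}

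\begin{lemma}\label{cells}
Let $1/d\ll1/k\ll1/\La$, and let $U\subseteq V$ be such that $V\setminus U$ is $\tau$-sparse. Then $U$ has a partition into $k$ \emph{cells} with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every vertex of $G$ has $(1\pm2\tau)d/k$ neighbours in each cell.
\item If $W$ and $W'$ are unions of $pk\ge1/\tau$ and $p'k\ge1/\tau$ cells, then $\|B[W,W']\|\le(\rho+7\tau)\sqrt{pp'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each vertex of $U$ into an independent uniformly random cell. Chernoff's bound gives (i) with high probability. The matrix Chernoff bound~\cite{Tropp} says that if $Y$ is a sum of independent positive semidefinite matrices of order at most $n$ and norm at most $s$, and $\|\E Y\|\le\mu$, then
\[
\Pr[\|Y\|>(1+\tau)\mu]\le n\exp(-\tau^2\mu/3s).
\]
Rows and columns of $B$ have squared length at most $1/d$. Applying the bound to the outer products of the rows in a cell $C$ gives $\|B[C,V]\|^2\le(1+\tau)\rho^2/k$. Given $C$, another cell $C'$ contains each vertex of $U\setminus C$ independently with probability $1/(k-1)$. A second application, to the columns of $B[C,V]$, gives $\|B[C,C']\|\le(\rho+3\tau)/k$. With high probability this holds for all $C\ne C'$. By (i) and the Schur test, $\|B[C,C]\|\le4/k$.

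The norm of a partitioned matrix is at most the norm of the matrix formed by the norms of its parts. So $\|B[W,W']\|\le(\rho+3\tau)\sqrt{pp'}+4/k$, which gives (ii).
\end{proof}

A union of $pk\ge1/\tau$ cells is called a \emph{block of density $p$}. By (i), it has $(1\pm2\tau)pn$ vertices. The next lemma makes the random walk between two blocks exactly uniform. Expectations and $L^2$-norms in its statement refer to uniform probability measures.

\begin{lemma}\label{kernel}
Let $X,Y\subseteq V$ and $\theta=O(\tau)$, with $|X|=(1\pm\theta)pn$ and $|Y|=(1\pm\theta)qn$. Suppose that each vertex of $X$ has $(1\pm\theta)qd$ neighbours in $Y$, each vertex of $Y$ has $(1\pm\theta)pd$ neighbours in $X$, and $\|B[X,Y]\|\le(\rho+\theta)\sqrt{pq}$. Then there is a stochastic matrix $\mathsf K$ from $X$ to $Y$, called a \emph{kernel}, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mathsf K(x,y)\le2P(x,y)/q$;
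\item $\mathsf K$ maps the uniform measure on $X$ to the uniform measure on $Y$;
\item if $\mathsf K$ maps a measure with density $f$ to one with density $f'$, then $\|f'-\E f'\|_2\le\bar\rho\|f-\E f\|_2$.
\end{enumerate}
If $X=Y$, then $\mathsf K$ can be taken symmetric.
\end{lemma}

\begin{proof}
Put $\omega(x,y)=P(x,y)/(pqn)$. The marginals of $\omega$ are uniform up to factors $1\pm O(\theta)$. For $f,g$ of mean zero,
\begin{equation}\label{bil}
\Big|\sum\omega(x,y)f(x)g(y)\Big|\le(\rho+O(\theta))\|f\|_2\|g\|_2.
\end{equation}
We correct the marginals by a signed flow that has absolute value $O(\theta)\omega(x,y)$ on each edge $xy$. To check the cut condition, let $X'\subseteq X$ and $Y'\subseteq Y$ have relative sizes $\alpha$ and $\alpha'$. Passing to complements, assume $\alpha+\alpha'\le1$. The net flow required across this cut is $O(\theta)(\alpha+\alpha')$. By \eqref{bil} for the centred indicator functions, $\omega(X',Y\setminus Y')+\omega(X\setminus X',Y')$ is at least
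\[
\alpha(1-\alpha')+\alpha'(1-\alpha)-2\rho\sqrt{\alpha\alpha'(1-\alpha)(1-\alpha')}-O(\theta)(\alpha+\alpha')\ge\Big(\frac{1-\rho}2-O(\theta)\Big)(\alpha+\alpha').
\]
So the flow exists by the max-flow min-cut theorem. It gives $\omega'=(1\pm O(\theta))\omega$ with exactly uniform marginals. By the Schur test, $\omega'$ also satisfies \eqref{bil}. Take $\mathsf K=|X|\omega'$, averaged with its transpose if $X=Y$.
\end{proof}

By (ii), applying a kernel does not increase the maximum of a density. For a block $W$ of density $p$ and $x\in V$, let $\mu_x$ be the uniform distribution on $N(x)\cap W$; the block will be clear from the context. Then $\mu_x(y)\le2P(x,y)/p$. Hence, if $S$ is $\theta$-sparse,
\begin{equation}\label{sp}
\mu_x(S)\le2\theta/p\qquad\text{and}\qquad\sum_{x\in S}\mu_x(y)\le2\theta/p,
\end{equation}
and the same bounds hold for the rows of a kernel into $W$. For a symmetric kernel $\mathsf K$ on a block $R$, property (iii) gives
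\begin{equation}\label{mix}
\mathsf K^t(x,y)=(1\pm1/n)/|R|\qquad\text{for }t\ge H/4.
\end{equation}

\subsection{Building matchings}
For a function $a$ on the edges of a graph and a fractional matching $z$, write $a(z)=\sum_ea(e)z(e)$. We identify a matching with its indicator function.

\begin{lemma}\label{round}
Let $z$ be a fractional matching in a bipartite graph with at most $n$ vertices on each side. Let $\mathcal A$ be a family of at most $3n$ nonnegative functions on the edges, and let $1/n\le\xi\le1/2$. Then there is a matching $M$ in the support of $z$ such that
\[
|a(M)-a(z)|\le\xi a(z)+\xi^{-2}\|a\|_\infty\log^5n\qquad\text{for all }a\in\mathcal A.
\]
\end{lemma}

\begin{proof}
Let $j=\lceil2\log_2n\rceil$ and $\gamma=\xi/(10j)$. Take $\lfloor2^jz(e)\rfloor$ copies of each edge $e$. By K\H onig's theorem, the resulting multigraph is a union of $2^j$ matchings. Its $a$-weight $w_0$ satisfies $|2^{-j}w_0-a(z)|\le\|a\|_\infty$.

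We halve the number of matchings $j$ times, as follows. Pair the matchings up, so that each pair forms disjoint paths and cycles. Delete each edge independently with probability $\gamma$. With high probability, every remaining component has at most $10\gamma^{-1}\log n$ edges. In each component, independently keep the edges of one of the two matchings, chosen at random. This leaves one matching from each pair.

Chernoff's bound, applied to both random steps, shows that the outcome can be chosen so that for all $a\in\mathcal A$ the total weight changes from $w_i$ to
\[
w_{i+1}=(1\pm3\gamma)w_i/2\pm O(\gamma^{-2}\|a\|_\infty\log^2n).
\]
Iterating this estimate gives the lemma.
\end{proof}

\subsection{Connecting pairs of vertices}

\begin{lemma}\label{connect}
Let $R$ be a block of density $p$, where $1/d\ll\theta\ll p\le1/\La$. Let $(x_i,y_i)$ be pairs of vertices outside $R$, possibly with $x_i=y_i$, whose entries form a $\theta$-sparse multiset. Let $H\le m_i\le\La^6$ be integers. Then $R$ contains disjoint paths, the $i$th having $m_i$ vertices, beginning in $N(x_i)$ and ending in $N(y_i)$. Their union is $\La^7\theta$-sparse.
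\end{lemma}

\begin{proof}
Let $\mathsf K$ be a symmetric kernel on $R$. For a pair $(x,y)$ with prescribed number $m$, choose $z_1,\dots,z_m$ with probability proportional to
\[
\mu_x(z_1)\mathsf K(z_1,z_2)\cdots\mathsf K(z_{m-1},z_m)\mu_y(z_m).
\]
By \eqref{mix}, the total weight is at least $1/(2|R|)$. One of $j-1$ and $m-j$ is at least $H/4$, so
\begin{equation}\label{bridge}
\Pr[z_j=z]\le4\big(\mu_x\mathsf K^{j-1}+\mu_y\mathsf K^{m-j}\big)(z).
\end{equation}
For $j<j'$, the weight of the event $z_j=z_{j'}$ is
\[
\sum_z(\mu_x\mathsf K^{j-1})(z)\,\mathsf K^{j'-j}(z,z)\,(\mu_y\mathsf K^{m-j'})(z).
\]
One of the three exponents is at least $H/4$, and the corresponding factor is at most $2/|R|$. Of the other two factors, one sums to $1$ over $z$ and the other is at most $2/(pd)$. So this event has probability $O(1/(pd))$.

Treat the pairs in turn. Suppose that the vertices used so far form a $\La^7\theta$-sparse set. By \eqref{sp}, \eqref{bridge} and the estimate just proved, the next walk is a path avoiding them with probability at least $1/2$. Sample it conditioned on this event. By \eqref{sp} and \eqref{bridge}, the conditional expected numbers of new vertices in $N(w)$ sum to at most $32\La^6\theta d$ over all pairs. By \eqref{mart} and a union bound over $w$, with positive probability the used set remains $\La^7\theta$-sparse throughout.
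\end{proof}

\section{Embedding small forests}\label{secsmall}

Throughout this section, $R$ is a block of density $p$ and $\mathsf K$ is a symmetric kernel on $R$. We call the Markov chain with transition matrix $\mathsf K$ the \emph{plain} walk.

\subsection{Steering a random walk}

\begin{lemma}\label{steer}
Let $L\ge1$ be an integer, let $\nu:R\to[0,\alpha]$, and let
\[
\sigma\ge\max\{64\alpha\bar\beta^{-L},\,2\nu(R)/|R|\}.
\]
Then for each $x\in R$ there is a distribution $Q_x$ on the $L$-step walks from $x$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the density of $Q_x$ with respect to the plain walk lies between $\De^{-O(L)}$ and $\De^{O(L)}$;
\item $\sum_x\nu(x)\,Q_x(\text{the walk ends at }y)\le(L+2)\sigma$ for every $y\in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=4(3/\bar\rho)^L=\De^{O(L)}$ and $\kappa=\sum_{t=0}^L\mathsf K^t$. For $S\subseteq R$ put
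\[
X_S=\{x\in R:\kappa(x,R\setminus S)<1/M\}.
\]
We claim that
\begin{equation}\label{hall}
\nu(X_S)\le\sigma|S|.
\end{equation}
This is clear if $s:=|S|/|R|\ge1/2$, so assume $s<1/2$. Let $T_L$ be the Chebyshev polynomial of degree $L$, and let $q(z)=T_L(z/\bar\rho)/T_L(1/\bar\rho)$. Since $T_L(1/\bar\rho)=(\bar\beta^{L/2}+\bar\beta^{-L/2})/2$, we have $q(1)=1$ and $|q|\le2\bar\beta^{-L/2}$ on $[-\bar\rho,\bar\rho]$. The coefficients of $T_L$ are at most $3^L$ in absolute value, so those of $q$ are at most $M/4$.

For $x\in X_S$ it follows that $|q(\mathsf K)\one_{R\setminus S}(x)|\le1/4$, and therefore $q(\mathsf K)(\one_S-s)(x)\ge1/4$. The function $\one_S-s$ has mean zero, so
\[
\frac{|X_S|}{16}\le\sum_{x\in R}\big(q(\mathsf K)(\one_S-s)(x)\big)^2\le4\bar\beta^{-L}|S|.
\]
This proves \eqref{hall}.

Form a network on two copies of $R$. Each $x$ in the first copy has supply $\nu(x)$, and each $y$ in the second can receive at most $\sigma$. For each $0\le t\le L$ there is an arc from $x$ to $y$ of capacity $M\nu(x)\mathsf K^t(x,y)$. Consider a cut whose source side meets the second copy in $S$. It pays $\sigma|S|$ for $S$, and at least $\nu(x)$ for every $x\notin X_S$. By \eqref{hall}, its capacity is at least $\nu(R)$. Hence there is a flow $\gamma_t(x,y)$ that carries all the supply.

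For $\nu(x)>0$, define a walk from $x$ as follows. Choose $(t,y)$ with probability $\gamma_t(x,y)/\nu(x)$. Run the plain walk for $t$ steps, conditioned to be at $y$ at time $t$, and then take $L-t$ plain steps. This law has density at most $(L+1)M$ with respect to the plain walk. For each $t$, the mass arriving at any vertex at time $t$ is at most $\sigma$, and plain steps preserve this bound. So the total mass ending at any vertex is at most $(L+1)\sigma$.

Let $Q_x$ use the plain walk with probability $\bar\beta^{-L}$ and the walk just defined otherwise. If $\nu(x)=0$, use the plain walk. The plain part adds at most $\alpha\bar\beta^{-L}\le\sigma$ in (ii), and by \eqref{par} it gives the lower bound in (i).
\end{proof}

\subsection{Embedding with room to spare}

\begin{lemma}\label{small}
There is a constant $C_1$ such that the following holds for $1/d\ll\theta\ll p\le1/\La$. Let $F$ be an admissible forest with at most $\theta n$ vertices whose anchors form a $\theta$-sparse multiset. Then $F$ has an embedding in $R$ with $\La^{C_1}\theta$-sparse image.
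\end{lemma}

\begin{proof}
Give each free root a random anchor. By Chernoff's bound, we may assume that the anchors form a $3\theta$-sparse multiset. Let $L\ge1$ be least with $(\bar\beta/b)^L\ge\La^7$. By \eqref{par}, $\De^L=\La^{O(1)}$ and $L=O(\log\log n)$.

We proceed in rounds. At the start of a round, the vertices not yet embedded form an admissible forest. After the first round, the anchor of each of its roots is the image of that root's parent. We maintain the invariant that these anchors form a $\La^5\theta$-sparse multiset.

In each round we sample pieces of size $\La^{O(1)}$ one after another. Each piece is sampled from a law described below, \emph{conditioned} on being injective and avoiding all vertices used earlier. We stop if this event ever has probability less than $1/2$. Until then, the conditioning at most doubles expectations. We apply \eqref{mart} to four counts in each neighbourhood and each round. There will be $O(\log n)$ rounds, so with positive probability all these applications succeed. We work on that event.

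\phase{Phase 1. Steer the first $L$ levels.}
The \emph{crown} of a root $r$ consists of the vertices at depth at most $L$ in its tree. Let $a_r\le\De b^L$ be the number at depth exactly $L$, and let $x_r$ be the anchor of $r$. Put $\nu=\sum_ra_r\mu_{x_r}$. By \eqref{sp},
\[
\nu\le\alpha:=2\De b^L\La^5\theta/p\qquad\text{and}\qquad\nu(R)\le\theta n.
\]
By the choice of $L$, Lemma~\ref{steer} applies with $\sigma=4\theta/p$.

Sample a crown as follows. Map $r$ to a vertex $x$ with law $\mu_{x_r}$. Map each further vertex according to the conditional law, under $Q_x$, of the next step given the images of its ancestors in the crown. Every path descending from $r$ then follows $Q_x$. By Lemma~\ref{steer}(i), each step has law at most $\La^{O(1)}\mathsf K$, entry by entry.

By Lemma~\ref{steer}(ii), the conditional expected numbers of depth-$L$ vertices mapped into $N(w)$ sum to at most
\[
2\cdot(L+2)\sigma\cdot2pd=16(L+2)\theta d.
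\]
By \eqref{mart}, their images form a $\La\theta$-sparse set. Similarly, Lemma~\ref{steer}(i) and \eqref{sp} show that the images of all the crowns form a $\La^{O(1)}\theta$-sparse set.

\phase{Phase 2. Follow the heavy paths.}
From each depth-$L$ vertex, embed the heavy path descending from it. Do this in stretches of $H$ new vertices, the last stretch possibly shorter. Each stretch is a plain walk from the preceding vertex, which we call its \emph{start}.

By \eqref{mix}, the last vertex of a full stretch takes any given value with conditional probability at most $4/|R|$. There are at most $\theta n$ stretches, so by \eqref{mart} these last vertices form a $40\theta$-sparse set. Thus the starts form a $2\La\theta$-sparse set. By \eqref{sp}, the conditional expected numbers of stretch vertices in $N(w)$ sum to at most $16H\La\theta d$. So, by \eqref{mart} again, the embedded heavy paths, including their top vertices, form a $40H\La\theta$-sparse set.

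\medskip
All anchors for the next round lie on these heavy paths, each with multiplicity at most $\De$. Since $40\De H\La\le\La^5$, the invariant is restored. Each new tree has at most half as many vertices as the tree it came from, so there are at most $\log_2n+1$ rounds. Hence the used set is always $\La^{C_1}\theta$-sparse, for a suitable constant $C_1$.

Finally, every step has law at most $\La^{O(1)}P/p$. So a piece meets itself or the used set with probability at most $\La^{O(1)}(\theta+1/d)/p<1/2$. The process therefore never stops early.
\end{proof}

\section{Proof of Theorem~\ref{main}(a)}\label{secalmost}

\subsection{Cutting the tree}
A \emph{link} in a rooted forest is a descending path $u_0u_1\cdots u_{H+1}$. Its \emph{ends} are $u_0$ and $u_{H+1}$. Its \emph{side trees} are the full subtrees rooted at those children of $u_0,\dots,u_H$ that are not on the link. To \emph{cut} a link is to delete $u_1,\dots,u_H$ and the side trees. This makes $u_0$ a leaf and $u_{H+1}$ a free root.

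\begin{lemma}\label{cut}
Let $F$ be a rooted forest on at most $n$ vertices, and let $0<\theta<1$. There are at most $\theta n$ disjoint links, none meeting a side tree of another, such that cutting them deletes at most $\theta n$ vertices and leaves a forest of height at most $\La^7/\theta$.
\end{lemma}

\begin{proof}
Let $D=\lceil\La^4/\theta\rceil$. Partition $F$ into maximal heavy paths. Split each into consecutive segments of $D$ vertices, ignoring a shorter final segment. The \emph{mass} of a segment is the number of vertices on it or in subtrees branching off its heavy path at one of its vertices. A descending path meets at most $\log_2n+1$ heavy paths, so the masses sum to at most $n(\log_2n+1)$.

Each segment contains $\lfloor D/(H+2)\rfloor$ disjoint links. Choose one whose cutting deletes the fewest vertices. Discard the chosen links that lie in side trees of other chosen links, and cut the rest. At most $2(H+2)n(\log_2n+1)/D\le\theta n$ vertices are deleted. A remaining descending path has at most $2D$ vertices on each heavy path, which gives the bound on the height.
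\end{proof}

\subsection{Embedding one layer at a time}
Let $F$ be an admissible forest whose vertices are partitioned into classes $C_1,\dots,C_m$, so that every child is in a later class than its parent. Let $W_1,\dots,W_m\subseteq V$ be disjoint. Give each root in $C_i$ a probability distribution on $W_i$. Give each non-root $v\in C_i$ whose parent lies in $C_j$ a substochastic matrix $\mathsf K_v$ from $W_j$ to $W_i$, supported on edges of $G$.

These data define a random partial homomorphism $\psi$, generated from the roots downwards with independent transitions. With the probability missing from a row of $\mathsf K_v$, the vertex $v$ and its descendants receive no image. Define the \emph{load} and the \emph{influence} by
\[
\ell(y)=\E|\psi^{-1}(y)|,\qquad g_v^y(x)=\E\big[\#\{u\ne v\text{ below }v:\psi(u)=y\}\,\big|\,\psi(v)=x\big].
\]

\begin{lemma}\label{layers}
Let $1/d\ll\eta\ll\gamma\le\min\{1/m,1/\La\}$. Suppose that all loads are at most $1-\gamma$ and all influences are at most $\eta$. Then there is an embedding $\phi$ of a subforest $F'\subseteq F$ that is closed under taking parents, with the following properties.
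\begin{enumerate}[label=\textup{(\roman*)}]
\item Each $C_i\cap V(F')$ is mapped into $W_i$, and each root of $F'$ is mapped into the support of its distribution.
\item For every $w\in V$ we have $|N(w)\cap\phi(F')|\ge\sum_{y\in N(w)}\ell(y)-\gamma d$. Consequently, $|F'|\ge\sum_y\ell(y)-\gamma n$.
\item Consider the vertices $v\notin F'$ whose parent is in $F'$ and for which $\mathsf K_v$ is stochastic. The images of their parents form a $\gamma$-sparse multiset.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\xi=\gamma/(10\De m)$. We process the classes in order. A vertex that is not embedded when its class is processed is discarded together with its descendants. For $y$ in $W_{i+1}\cup\dots\cup W_m$, let $\ell_i(y)$ be the expected load at $y$ if the random process is continued from the partial embedding reached after $i$ classes. Thus $\ell_0=\ell$. We maintain $|\ell_i(y)-\ell(y)|\le2i\xi$.

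For each $v\in C_i$ that has not been discarded, let $z(v,\cdot)$ be the law of its image given the current embedding. The rows of $z$ sum to at most $1$, and its column at $y\in W_i$ sums to $\ell_{i-1}(y)\le1$. So $z$ is a fractional matching. Apply Lemma~\ref{round} with the following functions of an edge $(v,x)$:
\begin{itemize}
\item for each $y$ in a later set $W_j$, the function $g_v^y(x)$;
\item for each $w\in V$, the indicator that $x\in N(w)$;
\item for each $w\in V$, the indicator that $v$ is a non-root, $\mathsf K_v$ is stochastic, and the parent of $v$ is mapped into $N(w)$.
\end{itemize}
Extend the embedding by the resulting matching $M$.

For a function $a$ of the first kind, $a(z)\le\ell_{i-1}(y)\le1$ and $\ell_i(y)-\ell_{i-1}(y)=a(M)-a(z)$. The difference is at most $\xi+\eta\xi^{-2}\log^5n\le2\xi$ in absolute value, as required. The second kind shows that at least $\sum_{y\in N(w)\cap W_i}\ell_{i-1}(y)-2\xi d$ vertices of $C_i$ are mapped into $N(w)$. Summing over $i$ gives the first part of (ii), and summing over $w$ gives the second. For the third kind, $a(z)$ is the number of relevant vertices $v$, which is at most $\De d$. At most $2\xi\De d$ of them are unmatched. Summing over $i$ gives (iii).
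\end{proof}

\subsection{The main embedding}
Theorem~\ref{main}(a) is the case $U'=U=V$ and $\delta=d^{-c}$ of the next proposition. Its second part will be used for spanning trees.

\begin{proposition}\label{bulk}
Let $1/d\ll1/k\ll\delta\ll1/\La$. Let $U$ be partitioned as in Lemma~\ref{cells}, and let $U'$ be a union of cells. Let $F$ be an admissible forest with $|F|\le|U'|-\delta n$ and at most $1/\delta$ anchored roots. Then $F$ has an embedding $\phi$ in $U'$.

Suppose in addition that $b\rho\le1-\eps$ and $|F|\ge|U'|-2\delta n$, and let $J\subseteq V(F)$. Then we may also require that $U'\setminus\phi(F)$ is $O(\delta)$-sparse, and that $\phi(J)\triangle W_J$ is $O(\delta)$-sparse for some union of cells $W_J$.
\end{proposition}

\begin{proof}
We say that we are in \emph{Case B} if the additional hypotheses hold, and otherwise in \emph{Case A}, where we put $J=\emptyset$. Choose
\[
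1/d\ll1/k\ll\eta\ll\sigma\ll\theta\ll\delta.
\]
Put $D=\La^7/\theta+1$. Let $Q=1/\eta$ in Case A and $Q=\eta^2n$ in Case B. Reserve disjoint blocks $R_1,\dots,R_4\subseteq U'$, each of density $\delta/10\pm1/k$.

\phase{Phase 1. Embed the top of the forest in $R_1$.}
Cut $F$ using Lemma~\ref{cut} with parameter $\theta$, and call the result $F^*$. Let $F_0$ consist of the vertices whose subtree in $F^*$ has more than $Q$ vertices. There are at most $n/Q$ of them at each depth, so $|F_0|\le Dn/Q\le D\eta n$. Embed $F_0$ in $R_1$ by Lemma~\ref{small}, with parameter $D\eta$.

Call the components of $F^*-F_0$ \emph{pieces}. Each has at most $Q$ vertices. If the root of a piece has a parent in $F_0$, anchor it at the image of that parent. A piece is \emph{anchored} or \emph{free} according to its root. The anchors of the pieces form a $\Gamma\eta$-sparse multiset, where $\Gamma=\theta^{-2}$. In Case B there are at most $\eta^{-3}$ anchored pieces.

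\phase{Phase 2. Assign blocks to the layers.}
Classify the vertices of the pieces by four attributes: their depth in their piece, whether the piece is anchored, whether they are ends of links, and whether they lie in $J$. This gives $m\le8D$ nonempty classes, which we order by depth. For a class $c$ with $N_c$ vertices, choose a block $W_c\subseteq U'$ with
\[
N_c+\sigma n\le|W_c|\le N_c+2\sigma n.
\]
Since $2m\sigma\le\theta$, these blocks can be chosen disjoint from each other and from $R_1,\dots,R_4$.

Give each free root the uniform distribution on its block. Give a root with anchor $x$ the distribution $\mu_x$ on its block. For each non-root, use a kernel from the block of its parent to its own block, fixing one kernel for each pair of blocks.

We verify the hypotheses of Lemma~\ref{layers} with $\gamma=\sigma/2$. Every vertex of a free piece is uniformly distributed on its block. So on these blocks the load is exactly $N_c/|W_c|\le1-\sigma$.

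\smallskip
\emph{Case B.} Start at a fixed vertex and take $t\ge1$ steps, the first by some $\mu_x$ or a kernel and the others by kernels, ending in $W_c$. We claim that the probability of ending at $y$ is
\begin{equation}\label{point}
\frac1{|W_c|}\pm\frac{4\bar\rho^{\,t-2}}{\sigma d}.
\end{equation}
A single step has density at most $4n/d$ with respect to the uniform distribution on its target block. This proves \eqref{point} for $t=1$. For $t\ge2$, it shows that the density after the first step, and the function $x\mapsto|W_c|\mathsf K(x,y)$ describing the last step, both have mean $1$ and $L^2$-norm at most $2\sqrt{n/d}$. Apply Lemma~\ref{kernel}(iii) to the $t-2$ middle steps, and then the Cauchy--Schwarz inequality, to get \eqref{point}.

At most $\De b^t$ vertices lie $t$ steps below a given vertex or anchor within a piece, and $b\bar\rho\le1$. So the errors in \eqref{point}, summed over all these vertices and all $t$, total at most $16\De^3D/(\sigma d)\le\eta^4$. Hence every influence is at most $Q/(\sigma n)+\eta^4\le\eta$. As there are at most $\eta^{-3}$ anchored pieces, we also get
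\begin{equation}\label{flat}
\ell(y)=N_c/|W_c|\pm\eta\qquad\text{for every class $c$ and every }y\in W_c.
\end{equation}
In particular, all loads are at most $1-\gamma$.

\smallskip
\emph{Case A.} Every influence is at most $4Q/(\sigma d)\le\eta$. To control the loads of the anchored pieces, we discard a few of their vertices. Let $L$ be least with $\bar\rho^L\le\sigma^3$. By \eqref{par}, $b^L=\sigma^{-O(1)}$.

In an anchored piece, every end of a link is a leaf. So all non-leaves at depth $s$ in anchored pieces belong to a single class. Denote its block by $W^{(s)}$. Fix a class $c$ at depth $t$ in the anchored pieces, and let $a_r$ be the number of its vertices in piece $r$. Start with the measure $n^{-1}\sum_ra_r\mu_{x_r}$, where $x_r$ is the anchor of piece $r$. Move it along the blocks $W^{(0)},\dots,W^{(t-1)},W_c$. Let $f_s^c$ be its density at depth $s$ with respect to the uniform distribution. Then $\E f_s^c=N_c/n$, and the load on $W_c$ is $nf_t^c/|W_c|$. By \eqref{sp},
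\[
\max f_s^c\le\max f_0^c\le4\Gamma\eta\max_ra_r.
\]

If $t\le L$, then $a_r\le\De b^L$. So $f_t^c\le\sigma/2$, and the load on $W_c$ is at most $1/2$. If $t>L$, then $a_r\le Q$ gives $f_0^c\le4\Gamma$, and so
\[
\|f_L^c-N_c/n\|_2\le4\Gamma\sigma^3.
\]
Let $S$ be the set of points of $W^{(L)}$ at which $f_L^c>N_c/n+\sigma/2$ for some class $c$ of depth greater than $L$. By Chebyshev's inequality, $|S|/|W^{(L)}|\le64m\Gamma^2\sigma^4\le\sigma^3$.

For each vertex $v$ at depth $L+1$ in an anchored piece, replace the rows of $\mathsf K_v$ indexed by $S$ with zero. This does not increase any influence. The surviving density at depth $L$ is at most $N_c/n+\sigma/2$, and later kernels preserve this bound. So the load on $W_c$ is now at most
\[
\frac{N_c+\sigma n/2}{|W_c|}\le1-\gamma.
\]
The expected number of vertices lost is at most $nm\cdot4\Gamma\sigma^3\le\sigma n$. Also, the anchored pieces have at most $\Gamma\eta n\cdot\De b^L\le\sigma n$ vertices at depth $L$, so $W^{(L)}$ is $O(\sigma)$-sparse.

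\phase{Phase 3. Embed the pieces.}
In either case, apply Lemma~\ref{layers}. At most $(\gamma+\sigma)n\le\theta n$ vertices of the pieces are left out. They form a rooted forest. Anchor each of its roots at the image of its parent if it has one, and otherwise keep its old anchor, if any. These anchors form a $\theta$-sparse multiset. This follows from Lemma~\ref{layers}(iii), the sparsity of the old anchors, and, in Case A, the sparsity of $W^{(L)}$. Embed this forest in $R_2$ by Lemma~\ref{small}. Now all of $F^*$ is embedded.

\phase{Phase 4. Restore the links.}
The image of an end of a link lies in the used part of $R_1\cup R_2$, or in the block of a class consisting of ends of links. Those blocks have at most $2\theta n+2m\sigma n\le3\theta n$ vertices in total. So the images of the ends form a $\La^{C_1+1}\theta$-sparse set. Embed the interiors of the links in $R_3$ by Lemma~\ref{connect}. The side trees have at most $\theta n$ vertices, and their anchors form a $\La^{C_1+10}\theta$-sparse multiset. Embed them in $R_4$ by Lemma~\ref{small}. This completes the embedding $\phi$.

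It remains to check the additional claims in Case B. The set $U'\setminus\bigcup_cW_c$ is a union of cells with at most $2\delta n+2\theta n$ vertices, so it is $O(\delta)$-sparse. By \eqref{flat} and Lemma~\ref{layers}(ii), the number of unused vertices of $\bigcup_cW_c$ in $N(w)$ is at most
\[
\sum_c|N(w)\cap W_c|\Big(\frac{2\sigma n}{|W_c|}+\eta\Big)+\gamma d=O(m\sigma d).
\]
Hence $U'\setminus\phi(F)$ is $O(\delta)$-sparse. Let $W_J$ be the union of the blocks of the classes contained in $J$. Then $\phi(J)\triangle W_J\subseteq R_1\cup\dots\cup R_4\cup(U'\setminus\phi(F))$, which is $O(\delta)$-sparse.
\end{proof}

\section{Proof of Theorem~\ref{main}(b)}\label{span}

Let $T\in\T(n,\De,b)$ and $h=\lceil\La^5\rceil$. A path in $T$ is \emph{bare} if all its interior vertices have degree two in $T$. By a lemma of Krivelevich~\cite{Kri}, in the form stated in~\cite[Lemma 2.1]{HY}, $T$ has at least $n/(4h)$ leaves or at least $n/(4h)$ vertex-disjoint bare paths of length $h$. In both cases, $\delta$ will be a small parameter and $e=\lceil\delta n\rceil$.

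\subsection{$T$ has many leaves}
Choose $1/d\ll1/k\ll\delta\ll1/\La$. Partition $V$ into $k$ cells by Lemma~\ref{cells}, and take a block $Z$ of density $\zeta=\La^{-7}\pm1/k$. The tree has at least $n/(4h\De)\ge|Z|+e$ leaves with distinct parents. Delete $|Z|+e$ such leaves to obtain a tree $F$, and let $J$ be the set of their parents.

Apply Proposition~\ref{bulk} to $F$, with a free root, and to $U'=V\setminus Z$. The uncovered vertices form a set $Y=Z\cup E$, where $E$ is $O(\delta)$-sparse. The set $X=\phi(J)$ has the same size as $Y$. It differs by an $O(\delta)$-sparse set from $W_J$, which is therefore a block of density $(1\pm O(\tau))\zeta$. By the Schur test,
\[
\|B[X,Y]\|\le\|B[W_J,Z]\|+O(\sqrt{\delta\zeta})\le(\rho+O(\tau))\zeta.
\]
So Lemma~\ref{kernel} applies to $X$ and $Y$ with $p=q=\zeta$. It gives a doubly stochastic matrix supported on the edges between them. By Birkhoff's theorem there is a perfect matching between $X$ and $Y$, which embeds the deleted leaves.

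\subsection{$T$ has many long bare paths}\label{bare}
We use Montgomery's template.

\begin{lemma}[\cite{Mon14}]\label{template}
For every large $m$ there is a bipartite graph with maximum degree at most $40$ and classes $X$ and $Y\cup Z^+$, where $|X|=3m$ and $|Y|=|Z^+|=2m$, with the following property. For every $Z'\subseteq Z^+$ of size $m$, there is a perfect matching between $X$ and $Y\cup Z'$.
\end{lemma}

\phase{Phase 0. Partition $V(G)$ and $T$.}
Choose $1/d\ll1/k\ll\delta\ll\zeta\ll\theta\ll\tau$. Partition $V$ into $k$ cells. Take disjoint blocks $R_1,\dots,R_4$ of density $\tau/10\pm1/k$, a further block $Z$ of density $\zeta\pm1/k$, and a further block of density $3\zeta\pm1/k$. Put
\[
m=|Z|-e(h-2),
\]
and let $Y$ consist of $2m$ vertices of the last block. As $|Z|\le2m$, we may identify $Z$ with a subset of $Z^+$ in Lemma~\ref{template} and delete the rest of $Z^+$ from the template.

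Root $T$, and repeatedly remove a minimal full subtree with at least $\theta n/(2\De)$ vertices. This partitions $T$ into at most $3\De/\theta$ subtrees, each with at most $\theta n$ vertices. One of them, $T_1$, contains at least $\theta n/\La^7\ge3m+e$ of the disjoint bare paths. Select $3m+e$ of these paths and delete their interiors from $T_1$. Embed what remains of $T_1$ in $R_1$ by Lemma~\ref{small}, with free roots.

Call $e$ of the selected paths \emph{collectors}. Choosing them at random, we can ensure that the images of their ends form an $O(\delta/\zeta)$-sparse set. Index the other $3m$ paths by $X$.

\phase{Phase 1. Build the absorbing paths.}
For each template edge $iz$, with $i\in X$ and $z\in Y\cup Z$, we build an \emph{absorber}. Write $H=2s$. Use Lemma~\ref{connect} to find in $R_2$ a path $c_1\cdots c_{2s}$ with both ends adjacent to $z$, doing this disjointly for all template edges. Use the lemma again in $R_3$ to join $c_j$ to $c_{2s+2-j}$, for each $2\le j\le s$, by a \emph{rung} with $H$ interior vertices.

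The absorber consists of the path and its rungs, and has at most $H^2$ vertices. The rungs, together with the edges $c_1c_2,c_3c_4,\dots,c_{2s-1}c_{2s}$, form a path from $c_1$ to $c_{s+1}$ that covers the absorber. The rungs, together with $c_1zc_{2s}$ and the edges $c_2c_3,\dots,c_{2s-2}c_{2s-1}$, form a path with the same ends that covers the absorber and $z$.

For each $i\in X$, use Lemma~\ref{connect} in $R_4$ to chain its at most $40$ absorbers between the images of the ends of the $i$th bare path. Since $41H+40H^2\le h-2$, we can choose the lengths so that the chain has exactly $h-2$ interior vertices. It can then absorb any one template neighbour of $i$ and become a path of length $h$. In these three applications of Lemma~\ref{connect}, the prescribed ends form $\La^{C_1+8}\theta$-sparse multisets, as required.

\phase{Phase 2. Embed the rest of the tree.}
Let $U$ be obtained from $V$ by removing $Y$, $Z$ and all vertices used so far. Then $V\setminus U$ is $\tau$-sparse, and
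\[
|U|=n-\big(|T_1|-(3m+e)(h-1)\big)-3m(h-2)-2m-|Z|=|T-T_1|+e.
\]
The forest $T-T_1$ has at most $3\De/\theta\le1/\delta$ components. Each is joined by a single edge to an embedded vertex of $T_1$. Root it at its end of that edge, and anchor it at the image of the other end. Partition $U$ afresh by Lemma~\ref{cells}, and apply Proposition~\ref{bulk} with $U'=U$. This embeds $T-T_1$ and leaves an $O(\delta)$-sparse set $E\subseteq U$ of exactly $e$ vertices.

\phase{Phase 3. Absorb the leftover.}
Assign one vertex of $E$ to each collector. Since $\delta/\zeta\ll\zeta$, Lemma~\ref{connect} applies in $Z$. Use it to join each vertex of $E$ to the two ends of its collector, by paths with $H$ and $h-2-H$ interior vertices. This embeds the collectors, covers $E$, and leaves exactly $m$ vertices $Z'\subseteq Z$. The template has a perfect matching between $X$ and $Y\cup Z'$. Let each chain absorb the vertex matched to it. This completes a spanning copy of $T$ and proves Theorem~\ref{main}.\qed

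\begin{thebibliography}{99}
\bibitem{A94} N.~Alon. Explicit Ramsey graphs and orthonormal labelings. \emph{Electron. J. Combin.} 1 (1994), R12.
\bibitem{A21} N.~Alon. Explicit expanders of every degree and size. \emph{Combinatorica} 41 (2021), 447--463.
\bibitem{AK} N.~Alon and N.~Kahale. Approximating the independence number via the $\theta$-function. \emph{Math. Programming} 80 (1998), 253--264.
\bibitem{AKS} N.~Alon, M.~Krivelevich and B.~Sudakov. Embedding nearly-spanning bounded degree trees. \emph{Combinatorica} 27 (2007), 629--644.
\bibitem{BCPS} J.~Balogh, B.~Csaba, M.~Pei and W.~Samotij. Large bounded degree trees in expanding graphs. \emph{Electron. J. Combin.} 17 (2010), R6.
\bibitem{Bol} B.~Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. \emph{European J. Combin.} 1 (1980), 311--316.
\bibitem{BJ} D.~Brada\v c and O.~Janzer. Hamiltonicity of regular sublinear expanders. arXiv:2605.15043.
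\bibitem{CVZ} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen. Multi-budgeted matchings and matroid intersection via dependent rounding. In \emph{Proc. SODA 2011}, 1080--1097.
\bibitem{CFM} F.~R.~K. Chung, V.~Faber and T.~A. Manteuffel. An upper bound on the diameter of a graph from eigenvalues associated with its Laplacian. \emph{SIAM J. Discrete Math.} 7 (1994), 443--457.
\bibitem{CLZ} A.~Cohen Antonir, L.~Lichev and M.~Zhukovskii. Universality in random graphs via optimal linking systems: trees and beyond. arXiv:2608.06358.
\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov. Hamiltonicity of expanders: optimal bounds and applications. arXiv:2402.06603.
\bibitem{FHMV} A.~Ferber, J.~Han, D.~Mao and R.~Vershynin. Hamiltonicity of sparse pseudorandom graphs. arXiv:2402.06177.
\bibitem{Fri} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195 (2008), no.~910.
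\bibitem{FP} J.~Friedman and N.~Pippenger. Expanding graphs contain all small trees. \emph{Combinatorica} 7 (1987), 71--76.
\bibitem{HY} J.~Han and D.~Yang. Spanning trees in sparse expanders. arXiv:2211.04758.
\bibitem{Hax} P.~E. Haxell. Tree embeddings. \emph{J. Graph Theory} 36 (2001), 121--130.
\bibitem{HMMP} J.~Hyde, N.~Morrison, A.~M\"uyesser and M.~Pavez-Sign\'e. Spanning trees in pseudorandom graphs via sorting networks. arXiv:2311.03185.
\bibitem{JKS} D.~Johannsen, M.~Krivelevich and W.~Samotij. Expanders are universal for the class of all spanning trees. \emph{Combin. Probab. Comput.} 22 (2013), 253--281.
\bibitem{Kri} M.~Krivelevich. Embedding spanning trees in random graphs. \emph{SIAM J. Discrete Math.} 24 (2010), 1495--1500.
\bibitem{MS} F.~J. MacWilliams and N.~J.~A. Sloane. \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.
\bibitem{Mon14} R.~Montgomery. Embedding bounded degree spanning trees in random graphs. arXiv:1405.6559.
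\bibitem{Mon19} R.~Montgomery. Spanning trees in random graphs. \emph{Adv. Math.} 356 (2019), 106793.
\bibitem{PS} M.~Pavez-Sign\'e. Spanning trees in the square of pseudorandom graphs. arXiv:2307.00322.
\bibitem{SV} B.~Sudakov and J.~Vondr\'ak. A randomized embedding algorithm for trees. \emph{Combinatorica} 30 (2010), 445--470.
\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12 (2012), 389--434.
\bibitem{Wang} Y.~Wang. On the number of distinct spanning trees in pseudorandom graphs. arXiv:2605.12742.
\end{thebibliography}

\appendix
\section{Proof of Theorem~\ref{low1}}

We slow the growth of a near-Ramanujan graph by removing widely separated edges. Modifications of this kind were used by Alon~\cite{A21}.

Put $b=\De-1$. Choose $\eps>0$ with $2\sqrt b+3\eps\le\rho\De$. Choose an integer $r$ with $2\De/r^2\le\eps$, and an integer $R>r$ with $\De b^{r-R}\le\eps$. A random $\De$-regular graph has all nontrivial eigenvalues at most $2\sqrt b+\eps$ in absolute value with high probability~\cite{Fri}. It has girth greater than $10R$ with probability bounded away from zero~\cite{Bol}. For large even $m$, let $G_0$ be an $m$-vertex graph with both properties, and let $A_0$ be its adjacency matrix.

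Let $M$ be a maximal set of edges at pairwise distance greater than $2R$. Replace each $uv\in M$ by loops of weight one at $u$ and $v$. The new adjacency matrix is
\[
A_1=A_0+\sum_{uv\in M}(\one_u-\one_v)(\one_u-\one_v)^{\mathsf T}.
\]
It is a $0/1$ matrix with row sums $\De$. Since $A_1\succeq A_0$, its eigenvalues are at least $-2\sqrt b-\eps$.

For an upper bound, let $s(x)$ be the distance in $G_0$ from $x$ to $V(M)$. Let $\chi(x)$ and $\psi(x)$ be the cosine and sine of $\frac\pi2\min\{s(x)/r,1\}$. For adjacent $x,y$ we have $0\le1-\chi(x)\chi(y)-\psi(x)\psi(y)\le2/r^2$. So, for a unit vector $f\perp\one$,
\[
\langle f,A_1f\rangle\le\langle\chi f,A_1\chi f\rangle+\langle\psi f,A_1\psi f\rangle+\eps.
\]
On $\{s<r\}$, which contains the support of $\chi$, the positive function $g=b^{-s/2}$ satisfies $A_1g\le2\sqrt b\,g$. At a loop this is the inequality $1+\sqrt b\le2\sqrt b$. By the weighted Schur test, the first term above is at most $2\sqrt b\|\chi f\|^2$. The vector $\psi f$ vanishes on $V(M)$, so the second term is at most
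\[
(2\sqrt b+\eps)\|\psi f\|^2+\De\langle\psi f,\one\rangle^2/m.
\]
Moreover,
\[
\langle\psi f,\one\rangle^2=\langle f,\psi-\one\rangle^2\le|\{s<r\}|\le2|M|b^r\le b^{r-R}m.
\]
Thus all nontrivial eigenvalues of $A_1$ have absolute value at most $2\sqrt b+3\eps\le\rho\De$.

Let $G$ have adjacency matrix $A_1\otimes A(K_{t+1})$. It is a simple $\De t$-regular graph on $m(t+1)$ vertices. Its nontrivial eigenvalues are at most $\max\{\rho\De t,\De\}=\rho\De t$ in absolute value, for large $t$.

Put $l=4R+3$. By the maximality of $M$ and the girth condition, at least one of the $b^l$ nonbacktracking continuations of length $l$ of any directed edge of $G_0$ uses an edge of $M$. Indeed, some edge of $M$ lies within distance $2R$ of an edge reached after $2R+2$ steps. So balls of radius $j$ in $G$ have $O(tb_1^j)$ vertices, where $b_1=(b^l-1)^{1/l}<b$. For a suitable $j=O(\log t)$, this is less than $b^j$. Hence $G$ does not contain the complete $b$-ary tree of height $j$, which has $t^{O(1)}$ vertices.\qed

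\section{Proof of Theorem~\ref{low2}}

We use a variant of the Cayley graphs of Alon~\cite{A94} and Alon and Kahale~\cite{AK}. Assume that $K$ is an integer and $\eps<1$. Fix $k\ge(2K+1)/\eps$, and let $q$ be a large power of two. For $x\in\mathbb F_q^*$ put
\[
v(x)=(x,x^3,\dots,x^{4k+1})\in\mathbb F_q^{2k+1}.
\]
We need two standard facts~\cite{MS}. By the BCH bound, any $4k+2$ of the vectors $v(x)$ are linearly independent over $\mathbb F_2$. By the Weil--Carlitz--Uchiyama bound, a polynomial $f$ of odd degree $j$ satisfies $|\sum_{x\in\mathbb F_q}(-1)^{\operatorname{Tr}f(x)}|\le(j-1)\sqrt q$.

For $i\in\{0,1\}$, let $W_i=\{x\ne0:\operatorname{Tr}(x^{4k+3})=i\}$. Let $G_0$ be the Cayley graph of $\mathbb F_q^{2k+1}$ with the distinct generators $v(x)+v(y)$, for $x\in W_0$ and $y\in W_1$. Its degree is $|W_0||W_1|=(1/4+o(1))q^2$. Each nontrivial eigenvalue is the product, over $i\in\{0,1\}$, of the sums
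\[
\sum_{x\in W_i}(-1)^{\operatorname{Tr}f(x)}=\frac12\sum_{x\ne0}\Big((-1)^{\operatorname{Tr}f(x)}+(-1)^i(-1)^{\operatorname{Tr}(f(x)+x^{4k+3})}\Big),
\]
where $f$ has odd degree at most $4k+1$. So these eigenvalues are $O_k(q)$.

Let $z\in W_0$, and suppose that $v(z)$ is a sum of $r\le2k$ generators. This is a relation with at most $4k+1$ terms, so every vector occurs in it an even number of times. Counting terms from $W_1$ shows that $r$ is even. Counting terms from $W_0$ shows that $r+1$ is even, a contradiction. As $G_0$ is vertex-transitive, its radius is greater than $2k$.

Replace each vertex of $G_0$ by an independent set of size $q^{2K}$, and each edge by a complete bipartite graph. The resulting graph $G$ still has radius greater than $2k$, and
\[
n=q^{2k+1+2K},\qquad d\ge q^{2K},\qquad d/\la=\Omega_k(q).
\]
Put $\De=\lceil n^{1/(2k)}\rceil+1=O(q^{1+\eps/2})$. Some tree in $\T(n,\De)$ has radius at most $2k$, and it cannot be a spanning tree of $G$. For large $q$ we have $(\De\log n)^K\le d$ and $\De^{1-\eps}\le d/\la$, as required.\qed

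\end{document}
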